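\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\U{{\mathbb U}}
\def\F{{\mathcal F}}
\def\ext{{\mathcal E}}
\def\de{\delta}
\def\la{\lambda}
\def\ve{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hypersurfaces of arbitrary signature]{Fourier restriction and Bochner--Riesz estimates for hypersurfaces of low regularity and arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study hypersurfaces of class $C^{2,\alpha}$ in $\R^{n+1}$ with $m$ principal curvatures of one sign and $n-m\ge m$ of the other. From the restriction estimate for the elliptic paraboloid, whose proof has recently been announced, we deduce that the extension operator of every such hypersurface is bounded on $L^p$ for $p>2+2/n+2m/n^2$. We also deduce that its Bochner--Riesz multipliers of order $\de>\frac m2|\frac12-\frac1p|$ are bounded on $L^p$ for $2\le p\le 2+2/n$. An unconditional example shows that the factor $m/2$ cannot be lowered for this class, and that the Bochner--Riesz conjecture is false for hyperbolic surfaces of any finite order of smoothness.
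\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with Fourier restriction to hypersurfaces whose principal curvatures have different signs. We allow any dimension and any signature, and we ask for little more regularity than is needed to define curvature.

In $\R^3$, the first results beyond the Stein--Tomas theorem were obtained by Lee \cite{L06} and Vargas \cite{V05} for the saddle $z=xy$. Passing from the saddle to its perturbations proved difficult. Buschenhenke, M\"uller and Vargas \cite{BMV21} obtained the range $p>10/3$ for $z=xy+h(y)$, with $h$ smooth, and either of finite type or flat with monotonic third derivative. General smooth surfaces of negative curvature were treated in \cite{BMV23} and \cite{GO24}. The range $p>22/7$ of Demeter and Wu \cite{DW25} for the saddle was extended to them by Guo, Liu and Xi \cite{GLX26}. Craig and Stovall \cite{CS26} reached the scaling line under a finite type condition. The arguments for general surfaces use a large number of derivatives.

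Much less is known in higher dimensions; for quadrics see \cite{Ba22}. For a general smooth hypersurface in $\R^{n+1}$, Hickman and Iliopoulou \cite{HI22} obtained
\begin{equation}\label{HI}
p>2+\frac8{3n-2m}\quad(n\text{ even}),\qquad p>2+\frac8{3n-2m+1}\quad(n\text{ odd}).
\end{equation}
Here $m$ is the smaller of the numbers of positive and of negative principal curvatures. We call $m$ the {\it index}. When $m=n/2$, \eqref{HI} is just the Stein--Tomas range $p>2+4/n$.

\medskip
Let $n\ge2$, put $e(s):=e^{2\pi is}$, and let
$$
p_c:=2+\frac2n
$$
be the critical exponent in Stein's restriction conjecture. For a hypersurface $S\subset\R^{n+1}$ with surface measure $\sigma$, and for the graph of a function $\phi$, the extension operators are
$$
\ext_Sf(z):=\int_Sf(\zeta)e(z\cdot\zeta)\,d\sigma(\zeta),\qquad \ext_\phi f(x,t):=\int_{\R^n} f(\xi)e(x\cdot\xi+t\phi(\xi))\,d\xi .
$$
Our input is the restriction conjecture for the elliptic paraboloid, the graph of $P(\xi):=|\xi|^2/2$:
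\begin{equation}\tag{H}\label{H}
\|\ext_Pf\|_{L^p(\R^{n+1})}\le C_p\|f\|_p\quad\text{for all $p>p_c$ and all $f$ supported in the unit ball.}
\end{equation}
For $n=2$, \eqref{H} is contained in the main theorem of the preprint \cite{OAI26}. For every $n$ it is a consequence of the local smoothing conjecture for the wave equation (cf. \cite{T99}), a proof of which has been announced by OpenAI; see the reports in \cite{Wa26} and \cite{Ku26}. We have not examined that proof, and we keep \eqref{H} as an explicit hypothesis. Our main result is the following.

\begin{thm}\label{main}
Assume \eqref{H}, and let $0<\alpha\le1$. Let $S\subset\R^{n+1}$ be a compact piece of a $C^{2,\alpha}$ hypersurface with non-vanishing Gaussian curvature and index $m$. Put
$$
p_m:=2+\frac2n+\frac{2m}{n^2}.
$$
Then $\|\ext_Sf\|_{L^p(\R^{n+1})}\le C_{S,p}\|f\|_{L^{p_m}(S)}$ for every $p>p_m$. In particular, $\ext_S$ maps $L^p(S)$ to $L^p(\R^{n+1})$ for these $p$.
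\end{thm}

Since $p_m\le2+3/n$, this goes beyond the Stein--Tomas range in every dimension and signature, and it always improves \eqref{HI}. For index $1$ in $\R^4$, and for index $2$ in $\R^5$, the exponent $3$ in \eqref{HI} becomes $26/9$ and $11/4$, respectively. In $\R^3$ we obtain $p>7/2$ for all $C^{2,\alpha}$ surfaces of negative curvature.

For $m\ge1$ the theorem falls short of the conjectured range $p>p_c$, and it says nothing about the scaling line. For smooth surfaces in $\R^3$, the range in \cite{GLX26} is larger.

\medskip
For the Bochner--Riesz problem, the same method gives a sharp result. If $\phi$ is defined on an open set $U\subset\R^n$ and $a\in C_0^\infty(U\times\R)$, let
$$
b_\de(\xi,\tau):=(\tau-\phi(\xi))_+^\de\,a(\xi,\tau).
$$
The Bochner--Riesz conjecture predicts that $b_\de$ is an $L^p$-multiplier for every $\de>0$ when $p_c'\le p\le p_c$.

\begin{thm}\label{BR}
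Assume \eqref{H}, and let $\phi\in C^{2,\alpha}(U)$ have non-degenerate Hessian of index $m$. If $a_0\in C_0^\infty(U)$, $2\le p\le p_c$, $\ve>0$ and $R\ge1$, then
\begin{equation}\label{smoothing}
\|e(t\phi(D))a_0(D)g\|_{L^p(\R^n\times[-R,R])}\le C_\ve R^{\frac1p+\frac m2(\frac12-\frac1p)+\ve}\|g\|_p .
\end{equation}
If $p_c'\le p\le p_c$ and $\de>\frac m2|\frac12-\frac1p|$, then $b_\de$ is a Fourier multiplier of $L^p(\R^{n+1})$.
\end{thm}

The next theorem does not depend on \eqref{H}. We write $\xi=(\xi_1,\xi_2,\xi_3)\in\R^m\times\R^m\times\R^{n-2m}$.

\begin{thm}\label{counter}
Let $1\le m\le n/2$ and $s\ge2$. There is a function $h\in C^s(\R^m)$, smooth away from the origin and with $D^2h(0)=0$, which has the following property. If
$$
\phi(\xi):=\xi_1\cdot\xi_2+\tfrac12|\xi_3|^2-h(\xi_2)
$$
and $a=1$ near the origin, then $b_\de$ is not an $L^p$-multiplier whenever $0<\de<\frac ms|\frac12-\frac1p|$.
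\end{thm}

Letting $s\downarrow2$, we see that the factor $m/2$ in Theorem \ref{BR} is optimal for the class of hypersurfaces considered there. So for these hypersurfaces the Bochner--Riesz problem depends on the signature. For $n=2$ the examples are one-variate perturbations of the saddle, as in \cite{BMV21}, and they violate the Bochner--Riesz conjecture however large $s$ is.

\medskip
The proofs have to overcome two obstacles. The first is that \eqref{H} concerns a single surface, and gives no direct control of interference between wave packets at intermediate scales. In Section \ref{sec:ell} we show that it implies a reverse square function estimate. We restart the wave at a well chosen time. By refined decoupling \cite{GIOW20}, its large values at that time carry so little mass that they can be absorbed. The converse implication is known \cite{C15}, and for $n=2$ the square function estimate also appears in \cite{Te26}.

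The second obstacle is the sign of the curvature. In Section \ref{sec:hyp} we cut each cap into slabs which are thin in the $m$ negative directions. A translation moves each slab to the place on the elliptic paraboloid which has the same normal, and translations do not affect square functions. We iterate this over scales in the manner of Pramanik and Seeger \cite{PS07}. The loss incurred is the one found by Bourgain and Demeter \cite{BD17} in $\ell^2$-decoupling for indefinite signature. In Section \ref{sec:glob} we trade this loss for an increase of $p$, by means of Bourgain's bush argument \cite{Bo91} and an induction on scales in the spirit of Wolff \cite{W01}.

\bigskip
\noindent\textsc{Convention:} We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on $n$, on $\alpha$, on fixed cutoff functions and on small parameters such as $\ve$ and $\de$, but not on the scale $R$. An estimate containing $R^\ve$ is meant to hold for every $\ve>0$. The {\it spectrum} of a function is the support of its Fourier transform. Throughout, $\rho:=R^{1/2}$. Hypothesis \eqref{H} is in force, except in Section \ref{sec:ex}.

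\section{Local $L^2$-norms and wave packets}

We use two known consequences of \eqref{H}. The first is the Kakeya maximal estimate in $\R^{n+1}$ (cf. \cite{Bo91}, \cite{T99}). In dual form it states that, for $\de$-tubes $T$ of unit length with $\de$-separated directions,
\begin{equation}\label{kakeya}
\Big\|\sum_Tb_T1_T\Big\|_{p_c/2}^{p_c/2}\lesssim\de^{n-\ve}\sum_Tb_T^{p_c/2},\qquad b_T\ge0 .
\end{equation}
The second is local smoothing for the Schr\"odinger equation: for $\chi\in C_0^\infty(\R^n)$,
\begin{equation}\label{LS}
\int_{-R}^R\|e(tP(D))\chi(D)g\|_{p_c}^{p_c}\,dt\lesssim R^{1+\ve}\|g\|_{p_c}^{p_c}.
\end{equation}
This follows from \cite[Theorem 1.1]{LRS13} by rescaling and interpolation with $L^2$.

\subsection{The class of phases}
Write $\xi=(\xi',\xi'')\in\R^{n-m}\times\R^m$ and $Q(\xi):=(|\xi'|^2-|\xi''|^2)/2$. Let $\F$ be the set of all $\phi\in C^{2,\alpha}(\R^n)$ with
$$
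\|D^2\phi(\xi)-D^2Q\|\le\tfrac12,\qquad\|D^2\phi(\xi)-D^2\phi(\eta)\|\le|\xi-\eta|^\alpha\qquad(\xi,\eta\in\R^n).
$$
For such $\phi$, the gradient $\nabla\phi$ is bi-Lipschitz. The class $\F$ is invariant under translation and under mollification.

It suffices to prove Theorems \ref{main} and \ref{BR} for $\phi\in\F$ and frequencies in $[0,1]^n$. Indeed, after an affine change of coordinates and a parabolic rescaling, a small piece of the hypersurface is the graph of $Q$ plus a function which is small in $C^{2,\alpha}$, and that function can be cut off. Adding an affine function to $\phi$ only shears the $(x,t)$-space, so we may always assume that $\nabla\phi(0)=0$.

We call a phase {\it regular at scale $R$} if its gradient is bi-Lipschitz and $|\partial^\beta\phi|\le C_\beta\rho^{|\beta|-2}$ for $|\beta|\ge2$. The phase $P$ is regular at every scale. For $\phi\in\F$, let $\phi_R\in\F$ be the mollification of $\phi$ at scale $1/\rho$ by an even bump function. Then $\phi_R$ is regular at scale $R$, and $r:=R(\phi-\phi_R)$ satisfies $|r|\lesssim1$ and $|\nabla r|\lesssim\rho$. Moreover,
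\begin{equation}\label{taylor}
\ext_\phi f(x,t)=\sum_{j\ge0}\frac{(2\pi it/R)^j}{j!}\,\ext_{\phi_R}(r^jf)(x,t).
\end{equation}

\subsection{Local $L^2$-norms}
Let $\ell>0$ and $2\le p\le\infty$. Denote by $\|g\|_{p,\ell}$ the $L^p$-norm of the function which equals $(|q|^{-1}\int_q|g|^2)^{1/2}$ on each cube $q$ of the grid $\ell\Z^n$. Norms of this kind were used by Guth \cite{Gu16}. We have
$$
\|g\|_{p,\ell}\le\|g\|_p,\qquad\|g\|_{p,\ell'}\lesssim\|g\|_{p,\ell}\quad\text{if }\ell'\ge\ell .
$$
We shall take $\ell=\rho$ on the physical side and $\ell=1/\rho$ on the frequency side.

Let $\theta$ range over the cubes of the grid $\rho^{-1}\Z^n$, with centers $c_\theta$. Let $\sum_\theta\chi_\theta=1$ be a partition of unity by translates of a smooth bump function, with $\chi_\theta$ supported in $2\theta$. Put $\omega_\rho(x):=\rho^{-n}(1+|x|/\rho)^{-n-1}$. The following facts are standard:
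\begin{gather}
\|(|g|^2*\omega_\rho)^{1/2}\|_p\sim\|g\|_{p,\rho},\qquad\sum_\theta|\chi_\theta(D)g|^2\lesssim|g|^2*\omega_\rho,\label{bessel}\\
\Big|\sum_jg_j\Big|^2*\omega_\rho\lesssim\sum_j|g_j|^2*\omega_\rho .\label{orth}
\end{gather}
In \eqref{orth}, the spectra of the $g_j$ lie in balls of radius $O(1/\rho)$ whose centers have bounded density at scale $1/\rho$.

\begin{lemma}\label{lip}
If $|\mu|\le1$ and $|\nabla\mu|\le\rho$ on $\R^n$, then $\|\mu(D)g\|_{p_c,\rho}\lesssim\|g\|_{p_c,\rho}$.
\end{lemma}

\begin{proof}
Decomposing the kernel dyadically, we write $\mu=\sum_{l\ge0}\mu_l$, where $\check\mu_l$ is supported in $|x|\lesssim2^l\rho$ and $\|\mu_l\|_\infty\lesssim2^{-l}$. Then $\mu_l(D)$ has norm $O(2^{-l})$ for $\|\cdot\|_{2,\rho}$ and norm $O(2^{-l+ln/2})$ for $\|\cdot\|_{\infty,\rho}$. We can interpolate and sum, because $n(\frac12-\frac1{p_c})<\frac12$.
\end{proof}

\subsection{Wave packets}
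Let $\phi$ be regular at scale $R$, and let $f\in L^2$ be supported in a fixed bounded set. Put $u_\theta:=\ext_\phi(\chi_\theta f)$. Choose bump functions $\tilde\chi_\theta$ which equal $1$ on $2\theta$ and are supported in $3\theta$. Expansion of $\chi_\theta f$ in a Fourier series gives
$$
f=\sum_Tc_Tf_T,\qquad f_T(\xi):=\rho^n\tilde\chi_\theta(\xi)e(-\nu\cdot\xi),\qquad c_T:=4^{-n}u_\theta(\nu,0).
$$
Here $T=(\theta,\nu)$ with $\nu\in\frac\rho4\Z^n$, and
\begin{equation}\label{parseval}
\rho^n\sum_\nu|c_{\theta,\nu}|^2\sim\|\chi_\theta f\|_2^2 .
\end{equation}
Integration by parts shows that, for every $N$ and every $\la\ge1$,
\begin{equation}\label{decay}
|\ext_\phi f_T(x,t)|\le C_N\la^N\big(1+|x-\nu+t\nabla\phi(c_\theta)|/\rho\big)^{-N},\qquad|t|\le\la R .
\end{equation}
For small $\de>0$, let $T^\de$ be the tube where $|t|\le R$ and $|x-\nu+t\nabla\phi(c_\theta)|\le\rho R^\de$.

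For a set $\U$ of packets, put $f_\U:=\sum_{T\in\U}c_Tf_T$. If the sets $\U_i$ have bounded overlap, then Parseval's identity gives $\sum_i\|f_{\U_i}\|_{L^2(\theta)}^2\lesssim\|f\|_{L^2(C\theta)}^2$. Hence
\begin{equation}\label{masks}
\sum_i\|f_{\U_i}\|_{p,1/\rho}^p\lesssim\|f\|_{p,1/\rho}^p,\qquad2\le p<\infty .
\end{equation}

\begin{lemma}\label{tubes}
For $p=p_c$ and $\la\ge1$,
$$
\int_{|t|\le\la R}\int\Big(\sum_\theta|u_\theta|^2\Big)^{p/2}dx\,dt\lesssim\la^CR^\ve\min\big\{\|f\|_{p,1/\rho}^p,\ R\,\|\check f\|_{p,\rho}^p\big\}.
$$
\end{lemma}

\begin{proof}
Let $1_T$ be the indicator function of the set where $|t|\le\la R$ and $|x-\nu+t\nabla\phi(c_\theta)|\le\rho$. By \eqref{decay} and Cauchy--Schwarz, $\sum_\theta|u_\theta|^2$ is bounded by $C\la^C$ times an average of translates of $G:=\sum_T|c_T|^21_T$.

The velocities $\nabla\phi(c_\theta)$ are $\gtrsim1/\rho$-separated. So \eqref{kakeya}, convexity and \eqref{parseval} give
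$$
\int G^{p/2}\lesssim\la^CR^{1+\ve}\rho^n\sum_\theta\Big(\sum_\nu|c_{\theta,\nu}|^2\Big)^{p/2}\lesssim\la^CR^\ve\|f\|_{p,1/\rho}^p .
$$
The same inequality holds with the roles of $\theta$ and $\nu$ interchanged:
$$
\int G^{p/2}\lesssim\la^CR^{1+\ve}\rho^n\sum_\nu\Big(\sum_\theta|c_{\theta,\nu}|^2\Big)^{p/2}.
$$
This is trivial on the region $|t|\le\rho$. On a dyadic region $|t|\sim L\ge\rho$, we localize $x$ to a ball of radius $L$, which we may center at the origin. We rescale by $1/L$ and apply the map $(x,t)\mapsto(x/t,1/t)$. The tubes become $\rho/L$-tubes with velocities $\nu/L$, so that \eqref{kakeya} applies again. By \eqref{bessel}, the last right-hand side is $\lesssim\la^CR^{1+\ve}\|\check f\|_{p,\rho}^p$.
\end{proof}

\section{A square function estimate for the elliptic paraboloid}\label{sec:ell}

In this section $\phi=P$, $p=p_c$ and $q:=2+4/n$. Thus $p/2-1=1/n$ and $q/2-1=2/n$. We first show that the $L^p$-norm of the datum in \eqref{LS} can be replaced by a smaller norm.

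\begin{prop}\label{amalgam}
For $\chi\in C_0^\infty(\R^n)$,
$$
\int_{-R}^R\|e(tP(D))\chi(D)g\|_p^p\,dt\lesssim R^{1+\ve}\|g\|_{p,\rho}^p .
$$
\end{prop}

We need the refined decoupling theorem \cite[Theorem 4.2]{GIOW20}, in the following form. Let $\ve>0$, and let $\de>0$ be small in terms of $\ve$. Let $\T$ be a finite set of packets with $|c_T|\sim\beta$. Let $Y\subset\R^n\times[-R,R]$ be a union of cubes of side $\rho$, each of which meets at most $\mu\ge1$ of the tubes $T^\de$, $T\in\T$. Then
\begin{equation}\label{refined}
\int_Y|\ext_Pf_\T|^q\lesssim R^\ve\mu^{q/2-1}\beta^q\,\#\T\,\rho^nR .
\end{equation}
The theorem is stated in \cite{GIOW20} on a ball of radius $R$; each tube meets only boundedly many balls of a standard covering.

\begin{proof}[Proof of Proposition \ref{amalgam}]
Write $[g]:=\|g\|_{\infty,\rho}$. Let $B=B(R)$ be the least constant such that
$$
\int_{-R}^R\|e(tP(D))g\|_p^p\,dt\le B\,R\,[g]^{p-2}\|g\|_2^2
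$$
for all $g\in L^2$ with spectrum in the unit ball. For such $g$ we have $|c_T|\lesssim[g]$ by \eqref{bessel}. Hence $|e(tP(D))g|\lesssim\rho^n[g]$ for $|t|\le R$, and $B$ is finite.

Split $\chi$ into pieces supported in balls of radius $1/2$, and use Galilean invariance and a dilation by $\sqrt2$. This gives, for all $g\in L^2$,
\begin{equation}\label{useB}
\int_{-2R}^{2R}\|e(tP(D))\chi(D)g\|_p^p\,dt\lesssim B\,R\,[g]^{p-2}\|g\|_2^2 .
\end{equation}
We shall prove that $B\lesssim R^\ve$. Fix $g$ with spectrum in the unit ball and $[g]=1$. Put $M:=\|g\|_2^2$, $u:=e(tP(D))g$, and
$$
w(x,t):=\sum_\theta\big(|u_\theta(\cdot,t)|^2*\omega_\rho\big)(x).
$$
For $|t|\le R$ we have $w\lesssim\rho^n$. By \eqref{orth} and the definition of $\omega_\rho$,
\begin{equation}\label{wprop}
|u(\cdot,t)|^2*\omega_\rho\lesssim w(\cdot,t),\qquad w(x,t)\lesssim(1+|x-y|/\rho)^{n+1}w(y,t).
\end{equation}

\smallskip\noindent{\it Step 1: choice of a good time.}
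Since $\|g\|_{p,\rho}^p\le M$, Lemma \ref{tubes} and Young's inequality give
\begin{equation}\label{first}
\int_{-R}^R\int w^{p/2}\lesssim R^{1+\ve}M .
\end{equation}
We claim that also
\begin{equation}\label{second}
\int_{-R}^R\int|u|^q(1+w)^{1-q/2}\lesssim R^{1+\ve}M .
\end{equation}
It suffices to show, for each $\la\ge1$, that the integral of $|u|^q$ over the set where $|t|\le R$ and $w\le\la$ is $\lesssim R^{1+\ve}\la^{q/2-1}M$.

The packets with $|c_T|\le R^{-n}$ sum to a bounded function whose squared $L^2(dx)$-norm is $O(M)$, so they are harmless. The others fall into $O(\log R)$ classes $\T$ on which $|c_T|\sim\beta\lesssim1$. By \eqref{parseval}, $\beta^2\#\T\rho^n\lesssim M$.

Recover $u_\theta(\cdot,0)$ from $u_\theta(\cdot,t)$ by means of the multiplier $\tilde\chi_\theta\, e(-tP)$. Its kernel is estimated as in \eqref{decay}, so Cauchy--Schwarz gives
$$
|c_{\theta,\nu}|^2\lesssim\big(|u_\theta(\cdot,t)|^2*\omega_\rho\big)(\nu-tc_\theta),\qquad|t|\le R .
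$$
Let a cube of side $\rho$ contain a point $(x,t)$ with $w(x,t)\le\la$. For each $\theta$, only $O(R^{n\de})$ tubes $T^\de$ meet this cube. Each of them satisfies $|c_T|^2\lesssim R^{(n+1)\de}(|u_\theta(\cdot,t)|^2*\omega_\rho)(x)$. Summing in $\theta$, we see that the cube meets $O(R^{(2n+1)\de}\la\beta^{-2})$ tubes from $\T$. Now \eqref{refined} yields \eqref{second}.

By \eqref{first} and \eqref{second}, there is a time $t_0\in[-R,R]$ such that $u_0:=u(\cdot,t_0)$ and $w_0:=w(\cdot,t_0)$ satisfy
\begin{equation}\label{goodtime}
\int w_0^{p/2}\,dx+\int|u_0|^q(1+w_0)^{1-q/2}\,dx\lesssim R^\ve M .
\end{equation}

\smallskip\noindent{\it Step 2: decomposition at time $t_0$.}
Let $\la:=R^{2n\ve}$ and $G:=\{w_0\le\la\}$. Choose an even Schwartz function $\kappa\ge0$ with integral $1$ and spectrum in the unit ball. Put $\kappa_\rho:=\rho^{-n}\kappa(\cdot/\rho)$ and $\eta:=1_G*\kappa_\rho$. Write $u_0=g_0+g_1+g_2$, where
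$$
g_0:=\eta u_0\,1_{\{|\eta u_0|\le\la^2\}},\qquad g_1:=\eta u_0\,1_{\{|\eta u_0|>\la^2\}},\qquad g_2:=(1-\eta)u_0 .
$$
Clearly $\|g_0\|_p^p\le\la^{2(p-2)}M$.

By \eqref{wprop} and the rapid decay of $\kappa$, we have $\eta(1+w_0)\lesssim\la$ and $[g_1]^2\le[\eta u_0]^2\lesssim\la$. Thus \eqref{goodtime} gives $\int|\eta u_0|^q\lesssim R^\ve\la^{2/n}M$, and so $\|g_1\|_2^2\lesssim R^\ve\la^{-6/n}M$. Consequently,
\begin{equation}\label{g1}
[g_1]^{p-2}\|g_1\|_2^2\lesssim R^\ve\la^{-5/n}M\le R^{-\ve}M .
\end{equation}

Next, $1-\eta=1_{\R^n\setminus G}*\kappa_\rho$. Hence \eqref{wprop} and \eqref{goodtime} give
$$
\|g_2\|_2^2\le\int_{\R^n\setminus G}|u_0|^2*\kappa_\rho\lesssim\int_{\R^n\setminus G}w_0\lesssim R^\ve\la^{-1/n}M=R^{-\ve}M .
$$
We do not control $[g_2]$, but we do after going back to time $0$. We have $e(-t_0P(D))g_2=Lg$, where
$$
L:=e(-t_0P(D))\,(1-\eta)\,e(t_0P(D))
$$
is a contraction on $L^2$. The function $1-\eta$ is integrable and has spectrum in $|\zeta|\le1/\rho$. Conjugation by $e(t_0P(D))$ turns multiplication by $e(\zeta\cdot x)$ into a modulation composed with a translation of length $|t_0\zeta|\le\rho$. So the restriction of $Lg$ to a cube of side $\rho$ depends only on the restriction of $g$ to a fixed dilate of that cube. Therefore $[Lg]\lesssim1$, and
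\begin{equation}\label{g2}
[Lg]^{p-2}\|Lg\|_2^2\lesssim R^{-\ve}M .
\end{equation}

\smallskip\noindent{\it Step 3: absorption.}
If $\chi=1$ on the unit ball, then
$$
u(\cdot,t)=e((t-t_0)P(D))\chi(D)(g_0+g_1)+e(tP(D))\chi(D)Lg .
$$
We apply \eqref{LS} to $g_0$, and \eqref{useB} to $g_1$ and $Lg$. By \eqref{g1} and \eqref{g2}, taking the supremum over $g$ yields
$$
B\le C_\ve R^{9\ve}+C_\ve R^{-\ve}B .
$$
As $B$ is finite, $B\lesssim R^{9\ve}$ for large $R$.

Finally, let $g$ be arbitrary with $\|g\|_{p,\rho}=1$. For $|t|\le R$, the kernel of $e(tP(D))\chi(D)$ is $O(|x|^{-N})$ when $|x|\gg R$. So we may assume that $g$ is supported in a cube of side $R$. Sort the cubes of side $\rho$ into $O(\log R)$ classes according to the dyadic size of the quadratic mean of $g$, with one class for all means below $R^{-n}$. The part $g'$ of $g$ on any one class satisfies $[g']^{p-2}\|g'\|_2^2\lesssim1$, and \eqref{useB} completes the proof.
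\end{proof}

Call a finite family $(F_j)$ in $L^p(\R^{n+1})$ {\it admissible for $\phi$ at scale $R$} if there are points $\xi_j\in B(0,C_0)$, at most $C_0$ of them in any ball of radius $R^{-1/2}$, such that $F_j$ has spectrum in
$$
\{(\xi,\tau):|\xi-\xi_j|\le C_0R^{-1/2},\ |\tau-\phi(\xi)|\le C_0R^{-1}\}.
$$
Implicit constants may depend on $C_0$.

\begin{cor}\label{ellSF}
If $(F_j)$ is admissible for $P$ at scale $R$, then
$$
\Big\|\sum_jF_j\Big\|_{p_c}\lesssim R^\ve\Big\|\Big(\sum_j|F_j|^2\Big)^{1/2}\Big\|_{p_c}.
$$
\end{cor}

\begin{proof}
Let $F:=\sum_jF_j$, and let $\psi$ be a Schwartz function with $\hat\psi=1$ on $[-C_0,C_0]$. Then
$$
F(\cdot,t)=R^{-1}\int\psi((t-s)/R)\,e((t-s)P(D))F(\cdot,s)\,ds .
$$
We use H\"older's inequality in $s$ and integrate in $t$ first. On the region $|t-s|\le2^lR$ we apply Proposition \ref{amalgam} at scale $2^lR$. The decay of $\psi$ then gives
$$
\|F\|_p^p\lesssim R^\ve\int\|F(\cdot,s)\|_{p,\rho}^p\,ds .
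$$
By \eqref{bessel}, \eqref{orth} and Young's inequality, $\|F(\cdot,s)\|_{p,\rho}\lesssim\|(\sum_j|F_j(\cdot,s)|^2)^{1/2}\|_p$.
\end{proof}

\section{Transfer to hypersurfaces of index $m$}\label{sec:hyp}

In this section again $p=p_c$, and we put
$$
\gamma:=\frac m2\Big(\frac12-\frac1{p_c}\Big),\qquad\text{so that}\quad p_c\gamma=\frac m{2n}.
$$

\subsection{The square function estimate}

\begin{prop}\label{hypSF}
Let $\phi\in\F$, and let $(F_j)$ be admissible for $\phi$ at scale $R$. Then, uniformly in $\phi$,
$$
\Big\|\sum_jF_j\Big\|_{p_c}\lesssim R^{\gamma+\ve}\Big\|\Big(\sum_j|F_j|^2\Big)^{1/2}\Big\|_{p_c}.
$$
\end{prop}

\begin{proof}
Fix a small $\de\in(0,\alpha/8)$, let $R$ be large, and let $k$ be the power of $2$ in $[R^\de,2R^\de)$. At the cost of a factor $O(k^{2n/\alpha})$, we may assume that all $\xi_j$ lie in one cube of side $k^{-2/\alpha}\ge R^{-1/2}$. On a fixed dilate of this cube, $D^2\phi$ is constant up to $O(k^{-2})$.

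We cut off the remainder in the second order Taylor expansion of $\phi$ at the center of the cube, and make an affine change of coordinates. After enlarging $C_0$, we may thus assume that $\nabla\phi(0)=0$ and
\begin{equation}\label{close}
\|D^2\phi-D^2Q\|\lesssim k^{-2}\quad\text{on }\R^n .
\end{equation}
For a dyadic cube $\Theta$ of side $\ell\ge R^{-1/2}$, put $F_\Theta:=\sum_{\xi_j\in\Theta}F_j$. Let $S_\ell:=(\sum_\Theta|F_\Theta|^2)^{1/2}$, the sum being over all dyadic cubes of side $\ell$. We claim that for $kR^{-1/2}\le\ell\le1$ and every $\ve'>0$,
\begin{equation}\label{step}
\|S_\ell\|_p\lesssim R^{\ve'}k^{m(\frac12-\frac1p)}\|S_{\ell/k}\|_p .
\end{equation}

Write $\Theta=\Theta'\times\Theta''\subset\R^{n-m}\times\R^m$, and divide $\Theta''$ into $k^m$ cubes $\sigma$ of side $\ell/k$. Let $F_{\Theta,\sigma}$ be the sum of the $F_\vartheta$ over the dyadic cubes $\vartheta\subset\Theta'\times\sigma$ of side $\ell/k$.

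\smallskip\noindent{\it Cutting into slabs.}
Let $\psi_\sigma$ be translates of one bump function on $\R^m$, such that $\psi_\sigma(D'')$ acts as the identity on $F_{\Theta,\sigma}$ and $\psi_\sigma$ is supported in a fixed dilate of $\sigma$. Consider the operator
$$
(G_{\Theta,\sigma})_{\Theta,\sigma}\longmapsto\Big(\sum_{\sigma\subset\Theta''}\psi_\sigma(D'')G_{\Theta,\sigma}\Big)_\Theta .
$$
By Plancherel's theorem it has norm $O(1)$ on $L^2(\ell^2)$. The kernels $\check\psi_\sigma$ all have the same modulus, so by Cauchy--Schwarz it has norm $O(k^{m/2})$ on $L^\infty(\ell^2)$. Interpolation gives
\begin{equation}\label{slabs}
\|S_\ell\|_p\lesssim k^{m(\frac12-\frac1p)}\Big\|\Big(\sum_{\Theta,\sigma}|F_{\Theta,\sigma}|^2\Big)^{1/2}\Big\|_p .
\end{equation}

\smallskip\noindent{\it Moving the slabs to the paraboloid.}
Let $c$ be the center of $\Theta'\times\sigma$, and let $v:=\nabla\phi(c)$. If $(c+\zeta,\tau)$ lies in the spectrum of $F_{\Theta,\sigma}$, then $|\zeta'|\lesssim\ell$ and $|\zeta''|\lesssim\ell/k$. By \eqref{close},
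\begin{align*}
\phi(c+\zeta)-\phi(c)&=v\cdot\zeta+\tfrac12|\zeta'|^2+O(\ell^2/k^2)\\
&=P(v+\zeta)-P(v)+O(\ell^2/k^2).
\end{align*}
For $\vartheta\subset\Theta'\times\sigma$, define
$$
G_\vartheta(x,t):=e\big(x\cdot(v-c)+t(P(v)-\phi(c))\big)F_\vartheta(x,t).
$$
Since $R^{-1}\le\ell^2/k^2$, the spectrum of $G_\vartheta$ lies in $|\tau-P(\xi)|\lesssim\ell^2/k^2$. Its projection to $\R^n$ lies within $O(\ell/k)$ of $v+c_\vartheta-c$, where $c_\vartheta$ is the center of $\vartheta$.

The $\xi''$-component of $c_\vartheta-c$ vanishes. Hence, by \eqref{close},
$$
v+c_\vartheta-c=\nabla\phi(c_\vartheta)+O(\ell/k^2).
$$
As $\vartheta$ ranges over all cubes of side $\ell/k$, in all the slabs, the points $\nabla\phi(c_\vartheta)$ are $\gtrsim\ell/k$-separated. So the whole family $(G_\vartheta)$ is admissible for $P$ at scale $(k/\ell)^2\le R$, with a constant which does not depend on $k$.

Give each slab an independent random sign, and apply Corollary \ref{ellSF} to the signed family. The modulation is the same for all $\vartheta$ in one slab. Khintchine's inequality therefore yields
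$$
\Big\|\Big(\sum_{\Theta,\sigma}|F_{\Theta,\sigma}|^2\Big)^{1/2}\Big\|_p\lesssim R^{\ve'}\Big\|\Big(\sum_\vartheta|G_\vartheta|^2\Big)^{1/2}\Big\|_p=R^{\ve'}\|S_{\ell/k}\|_p .
$$
Together with \eqref{slabs}, this proves \eqref{step}.

\smallskip
Starting from $|\sum_jF_j|\lesssim S_1$, we apply \eqref{step} $J$ times, where $k^J\le R^{1/2}<k^{J+1}$. Note that $J\le1/(2\de)$. At the last scale each cube contains $O(k^n)$ of the points $\xi_j$, so Cauchy--Schwarz costs a further factor $O(k^{n/2})$. The total constant is
$$
\lesssim k^{2n/\alpha+n/2}\,R^{\ve'/(2\de)}\,R^\gamma .
$$
It remains to choose first $\de$ and then $\ve'$ sufficiently small.
\end{proof}

\begin{remark}
The exponent $\gamma$ is sharp even for $\phi=Q$. To see this, take smoothly truncated plane waves whose frequencies form an $R^{-1/2}$-lattice in an $m$-dimensional subspace on which $Q$ vanishes. A proof of the full restriction conjecture for $m\ge1$ therefore cannot rest on this square function alone.
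\end{remark}

\subsection{Estimates at the critical exponent}

\begin{prop}\label{critical}
Let $\phi\in\F$, and let $f$ be supported in $[-1,2]^n$. Then, uniformly in $\phi$,
$$
\|\ext_\phi f\|_{L^{p_c}(\R^n\times[-R,R])}\lesssim R^{\gamma+\ve}\min\big\{\|f\|_{p_c,1/\rho},\ R^{1/p_c}\|\check f\|_{p_c,\rho}\big\}.
$$
\end{prop}

\begin{proof}
Replacing $f$ by $r^jf$ increases either norm on the right by at most a factor $C^{j+1}$. This is obvious for the first norm, and follows from Lemma \ref{lip} for the second. By \eqref{taylor}, we may thus assume that $\phi$ is regular at scale $R$.

Let $\psi$ be a Schwartz function with compact spectrum and $|\psi|\ge1$ on $[-1,1]$. The functions $\psi(t/R)u_\theta(x,t)$ form an admissible family for $\phi$ at scale $R$. Apply Proposition \ref{hypSF}, and then Lemma \ref{tubes} with $\la=1,2,4,\dots$
\end{proof}

\begin{proof}[Proof of Theorem \ref{BR}]
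We have $\|a_0(D)g\|_{p_c,\rho}\lesssim\|g\|_{p_c}$. So Proposition \ref{critical} gives \eqref{smoothing} for $p=p_c$, and interpolation with Plancherel's theorem gives the remaining cases.

Let $b\in C_0^\infty(\R)$. The multiplier $b(R(\tau-\phi(\xi)))a_0(\xi)$ maps $G$ to
$$
R^{-1}\int\check b((t-s)/R)\,e((t-s)\phi(D))a_0(D)G(\cdot,s)\,ds .
$$
As in the proof of Corollary \ref{ellSF}, \eqref{smoothing} shows that this operator has norm $\lesssim R^{\frac m2(\frac12-\frac1p)+\ve}$ on $L^p$, for $2\le p\le p_c$. Choose $a_0=1$ on the projection of the support of $a$. Then
$$
b_\de(\xi,\tau)=a(\xi,\tau)\sum_{l\ge0}2^{-l\de}\,b^{(l)}\big(2^l(\tau-\phi(\xi))\big)\,a_0(\xi),
$$
where the $b^{(l)}$ form a bounded set in $C_0^\infty(\R)$. We sum in $l$, and use duality for $p<2$.
\end{proof}

\section{A perturbation of finite smoothness}\label{sec:ex}

\begin{proof}[Proof of Theorem \ref{counter}]
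Let $0\ne b\ge0$ be smooth and supported in $(0,1)^m$. For $l\ge2$, let $N=N_l:=2^{l^2}$. Let $\Lambda_l$ be the set of all $j\in\Z^m$ with $N^{-1}(j+[0,1]^m)\subset2^{-l}[1,\frac32]^m$, so that $\#\Lambda_l\sim(2^{-l}N)^m$.

Choose each point of $\Lambda_l$ independently with probability $1/2$. Symmetrization and Khintchine's inequality show that some subset $J_l\subset\Lambda_l$ satisfies
\begin{equation}\label{random}
\int_{|w|\le1/(10m)}\Big|\sum_{j\in J_l}e(j\cdot w)\Big|\,dw\gtrsim(2^{-l}N)^{m/2}.
\end{equation}
Define
$$
h:=\sum_{l\ge2}h_l,\qquad h_l(y):=l^{-1}N_l^{-s}\sum_{j\in J_l}b(N_ly-j).
$$
The bumps have disjoint supports, and those in $h_l$ have $C^s$-norm $O(1/l)$. So $h$ has the required regularity.

Suppose that $b_\de$ is an $L^p$-multiplier, where by duality we may take $p>2$. It is continuous, so by de Leeuw's theorem \cite{dL65} its restriction to the subspace $\xi_1=0$, $\xi_3=0$, $\tau=0$ is a multiplier of $L^{p'}(\R^m)$. Near the origin this restriction equals $h^\de$.

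Let $\hat g_l(y):=\zeta(2^ly)$, where $\zeta$ is smooth, equals $1$ on $[1,\frac32]^m$ and is supported in $[\frac78,\frac74]^m$. Then $\|g_l\|_{p'}\lesssim1$. For large $l$, the multiplier maps $g_l$ to the inverse Fourier transform of $h_l^\de$, which is
$$
l^{-\de}N^{-s\de-m}\,(b^\de)^\vee(w/N)\sum_{j\in J_l}e(j\cdot w/N).
$$
Since $b^\de\ge0$, the function $|(b^\de)^\vee|$ is bounded below on $|w|\le1/(10m)$. By \eqref{random} and H\"older's inequality, the $L^{p'}$-norm of the image of $g_l$ is
$$
\gtrsim l^{-\de}\,2^{-lm/2}\,N_l^{\,m(\frac12-\frac1p)-s\de}.
$$
This is unbounded in $l$ if $s\de<m(\frac12-\frac1p)$.
\end{proof}

\section{Passage to global restriction estimates and proof of Theorem \ref{main}}\label{sec:glob}

In this section $p=p_m$. This exponent is chosen so that
\begin{equation}\label{balance}
\frac n4\,(p-p_c)=\frac m{2n}=p_c\gamma .
\end{equation}

\subsection{Removing the loss $R^\gamma$}
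Let $R$ be a power of $4$. Denote by $A(R)$ the least constant such that
$$
\|\ext_\phi f\|_{L^p(\R^n\times I)}\le A(R)\|f\|_{p,1/\rho}
$$
for all $\phi\in\F$, all intervals $I$ of length $R$ and all $f$ supported in $[0,1]^n$. Plancherel's theorem and the trivial $L^\infty$-bound give $A(R)\lesssim R^{1/p}$. As $\F$ is translation invariant, the same inequality holds for $f$ supported in $[-1,2]^n$, with $3^nA(R)$ in place of $A(R)$.

\begin{prop}\label{local}
$A(R)\lesssim R^\ve$.
\end{prop}

\begin{proof}
Fix a small $\de>0$, let $R$ be large, and let $R'\sim R^{1-\de}$ be a power of $4$. Multiplying $f$ by a unimodular function, we may take the time interval to be $[0,R]$. By \eqref{taylor} we may assume, at the cost of a constant, that $\phi$ is regular at scale $R$. Normalize $\|f\|_{p,1/\rho}=1$. Then also $\|f\|_2\le1$ and $\|f\|_{p_c,1/\rho}\le1$.

Let $\T_0$ be the set of packets with $|c_T|\le R^{-n}$. By \eqref{decay}, $|\ext_\phi f_{\T_0}|\lesssim R^{-n/2}$ for $|t|\le R$. The other packets form $O(\log R)$ classes $\T_\beta$ on which $|c_T|\sim\beta$. Put $\mu:=\rho^{-n/2}\beta^{-1}$. By \eqref{parseval}, $\#\T_\beta\lesssim\mu^2$.

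We remove bushes from $\T_\beta$ one at a time. If some point of $\R^n\times[0,R]$ lies in more than $\mu$ of the remaining tubes $T^\de$, we remove these tubes and call them a {\it bush}, with that point as its {\it center}. This stops after $O(\mu)$ bushes have been removed. Every point then lies in at most $\mu$ of the remaining tubes.

Divide $[0,R]$ into intervals $I$ of length $R'$. Let $\U_{\beta,I}$ be the union of the bushes from $\T_\beta$ whose centers lie in $\R^n\times3I$. Each packet belongs to at most four of these sets. Write
$$
f=\sum_\beta f_{\U_{\beta,I}}+g_I .
$$

\smallskip\noindent{\it The nearby bushes.}
By the definition of $A(R')$ and by \eqref{masks}, for each $\beta$,
$$
\sum_I\|\ext_\phi f_{\U_{\beta,I}}\|_{L^p(\R^n\times I)}^p\lesssim A(R')^p\sum_I\|f_{\U_{\beta,I}}\|_{p,1/\rho}^p\lesssim A(R')^p .
$$

\smallskip\noindent{\it The remainder.}
Let $z\in\R^n\times I$, and consider a bush whose center lies outside $\R^n\times3I$. A tube of this bush which contains $z$ passes through two given points whose time coordinates differ by at least $R'$. Its velocity therefore lies in a given ball of radius $O(\rho R^\de/R')=O(R^{2\de}/\rho)$. This leaves $O(R^{2n\de})$ choices of $\theta$, and for each of them $O(R^{n\de})$ choices of $\nu$.

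Hence $z$ lies in $O(R^{3n\de}\mu)$ tubes from $\T_\beta\setminus\U_{\beta,I}$. The tubes which miss $z$ are negligible by \eqref{decay}. Since $\mu\beta=R^{-n/4}$, we obtain
$$
\|\ext_\phi g_I\|_{L^\infty(\R^n\times I)}\lesssim R^{-n/4+4n\de}.
$$
On the other hand, \eqref{masks} gives $\|g_I\|_{p_c,1/\rho}\lesssim1$. By Proposition \ref{critical} and \eqref{balance},
$$
\int_{\R^n\times I}|\ext_\phi g_I|^p\lesssim R^{(-n/4+4n\de)(p-p_c)}\,R^{p_c\gamma+\de}\le R^{5\de}.
$$

\smallskip
There are $O(R^\de)$ intervals $I$. Altogether,
$$
A(R)\lesssim(\log R)\,A(R')+R^{3\de}.
$$
The finite number $\kappa:=\limsup_{R\to\infty}\log A(R)/\log R$ thus satisfies $\kappa\le\max\{(1-\de)\kappa,3\de\}$. So $\kappa\le3\de$, and $\de$ was arbitrary.
\end{proof}

\subsection{Removing the loss $R^\ve$}
We follow Tao \cite{T99}, and include the argument because $\phi$ is not smooth. Fix $\phi\in\F$ with $\nabla\phi(0)=0$, and let $f$ be supported in $[0,1]^n$. For $\chi\in C_0^\infty(\R^n)$ we have
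\begin{equation}\label{vdc}
|\ext_\phi\chi(z)|\lesssim(1+|z|)^{-1/2}.
\end{equation}
For $|x|\gg|t|$ this follows from one integration by parts. Otherwise it follows from van der Corput's lemma in the first variable, in which the second derivative of $\phi$ is at least $1/2$.

Call $N$ balls $B(z_j,R)$ {\it sparse} if their centers are $(NR)^{C_1}$-separated, where $C_1$ is a large dimensional constant. We claim that for such balls
\begin{equation}\label{sparse}
\sum_j\|\ext_\phi f\|_{L^p(B(z_j,R))}^p\lesssim R^\ve\|f\|_p^p .
\end{equation}
Let $\psi$ be a Schwartz function on $\R^{n+1}$ with compact spectrum and $|\psi|\ge1$ on the unit ball. We may assume that $R$ is large. Put
$$
V_jf(z):=\psi((z-z_j)/R)\,\ext_\phi f(z).
$$
Then $\|\widehat{V_jf}\|_\infty\lesssim R\|f\|_\infty$, and $\|V_j\|_{2\to2}^2\lesssim R$ by Plancherel's theorem in $x$.

For the $L^2$-estimate we insert a smooth cutoff which equals $1$ on $[0,1]^n$. By \eqref{vdc}, for $j\ne k$ the Hilbert--Schmidt norm of $V_jV_k^*$ is $\lesssim R^{n+2}|z_j-z_k|^{-1/2}\le1/N$. Schur's test gives $\sum_j\|\widehat{V_jf}\|_2^2\lesssim R\|f\|_2^2$. By interpolation,
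$$
\sum_j\|\widehat{V_jf}\|_p^p\lesssim R^{p-1}\|f\|_p^p .
$$
The spectrum of $V_jf$ is covered by the graphs of $\phi+\la$ over $[-1,2]^n$, with $|\la|\lesssim1/R$. We apply Proposition \ref{local} on each graph, and then Minkowski's and H\"older's inequalities in $\la$. This gives
$$
\|V_jf\|_{L^p(B(z_j,R))}^p\lesssim R^{\ve+1-p}\|\widehat{V_jf}\|_p^p,
$$
and \eqref{sparse} follows.

By the covering lemma \cite[Lemma 3.3]{T99}, for every $J\ge1$ a union $E$ of $N$ unit cubes can be covered by $O(JN^{1/J})$ sparse families of balls of radius $O(N^{C^J})$. Let $\eta>0$. Choosing first $J$ large and then $\ve$ small, we deduce from \eqref{sparse} that
$$
\int_E|\ext_\phi f|^p\le C_\eta N^\eta\|f\|_p^p .
$$
Derivatives of $\ext_\phi f$ are extensions of bounded multiples of $f$. By Sobolev's inequality, the same bound therefore holds for the sum of $\sup|\ext_\phi f|^p$ over the $N$ cubes.

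Thus the $N$-th largest of the suprema of $|\ext_\phi f|$ over the unit lattice cubes is $\lesssim N^{(\eta-1)/p}\|f\|_p$. Given $\tilde p>p=p_m$, we take $\eta$ so small that $(1-\eta)\tilde p>p$. Summing in $N$, we obtain
$$
\|\ext_\phi f\|_{L^{\tilde p}(\R^{n+1})}\lesssim\|f\|_{p_m}.
$$
This completes the proof of Theorem \ref{main}.\qed

\end{document}
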